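\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
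\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Concordance of Surfaces in Non-Simply-Connected 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for two connected surfaces in a compact orientable 4-manifold to be concordant, provided that one of them carries the fundamental group or has an algebraically dual sphere. The fundamental group is arbitrary, and the surfaces may be non-orientable and have boundary. If the surfaces are not spherically characteristic, the only obstructions are the normal Euler number and the bordism class of the double curves of a homotopy. In particular, such surfaces which carry the fundamental group are concordant exactly when they are homotopic and have the same normal Euler number. In the spherically characteristic case we find three further obstructions, and prove that there are no others. As an application, the concordance class of the torus $S^1\times K\subset S^1\times S^3$ determines, and is determined by, the Arf invariant of the knot $K$.
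\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected oriented smooth 4-manifold with fundamental group $\pi$, and let $S$ be a compact connected surface. Let $f_0,f_1\colon S\to X$ be proper embeddings which agree on $\del S$, and write $\Sigma_i=f_i(S)$. A \textit{homotopy} from $f_0$ to $f_1$ will mean a proper map $F\colon S\times I\to X\times I$ which restricts to $f_i$ on $S\times\{i\}$ and to $f_0\times\id$ on $\del S\times I$. It is a \textit{concordance} if it is an embedding. We call the submanifolds $\Sigma_0$ and $\Sigma_1$ concordant if they have concordant parametrisations.

Kervaire proved that all 2-spheres in $S^4$ are concordant \cite{Ker}, and Blanl{\oe}il--Saeki classified all closed connected surfaces in $S^4$ \cite{BS}. Sunukjian treated orientable surfaces in simply-connected 4-manifolds \cite{Sun}. Hellsten completed the simply-connected case, showing that the diffeomorphism type, the homology class and the normal Euler number determine the concordance class \cite[Theorem A]{Hel}.

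When $\pi\neq1$, the known classifications concern orientable surfaces which have a dual sphere and whose fundamental group maps trivially to $\pi$. They are due to Freedman--Quinn \cite[Chapter 10]{FQ}, Stong \cite{Sto} and Klug--Miller \cite{KM1,KM2}. Klug--Miller asked what ensures, and what obstructs, concordance when the map $\pi_1(S)\to\pi$ is non-trivial \cite[Question 8.1]{KM1}. They also asked whether Stong's obstruction extends to higher genus \cite[Question 3.9]{KM2}. Niu recently found new obstructions for $\pi_1$-injective surfaces, indexed by double cosets \cite{Niu}.

In this paper we give a complete set of obstructions under one hypothesis, which holds in all of the classifications above. Let $H\leq\pi$ be the image of $\pi_1(S)$ under $f_0$, and let $\wt\Sigma_0$ be the preimage of $\Sigma_0$ in the universal cover $\wt X$. The hypothesis is that
\begin{equation}\label{star}\tag{$*$}
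\text{either\quad (a) } H=\pi,\qquad\text{or\quad (b) } H_1(\wt X\setminus\wt\Sigma_0;\Z)=0.
\end{equation}
Condition (a) is automatic if $X$ is simply-connected. Condition (b) says that $\Sigma_0$ has an algebraically dual sphere. It holds whenever a meridian is null-homotopic in $X\setminus\Sigma_0$.

Recall that $\Sigma_0$ is \textit{$s$-characteristic} if $A\cdot A\equiv A\cdot\Sigma_0\bmod 2$ for every immersed 2-sphere $A$ in $X$. Write $e(f_i)$ for the normal Euler number, computed using the same framing of the boundary for $i=0,1$.

\begin{mainthm}\label{thm:A}
Suppose that $f_0$ satisfies \eqref{star} and is not $s$-characteristic. Then $f_0$ and $f_1$ are concordant if and only if $e(f_0)=e(f_1)$ and there is a homotopy $F$ from $f_0$ to $f_1$ with $\mu(F)=0$.
\end{mainthm}

Here $\mu(F)$ is the bordism class of those double curves of $F$ along which two different lifts of $F$ meet. When $S$ is orientable, it lies in the group
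\begin{equation}\label{eq:Q}
\bigoplus_{\{x,y\}}H_1\big(\Stab_\pi\{x,y\};\Z\big),
\end{equation}
where the sum runs over the $\pi$-orbits of unordered pairs of distinct elements of $\pi/H$. If $H=1$, there is one copy of $\Z/2$ for each involution in $\pi$, and $\mu$ is the count which defines the Freedman--Quinn invariant. Niu's counts are the images of $\mu$ under the maps $\Stab_\pi\{x,y\}\to\Z/2$ which record whether $x$ and $y$ are exchanged.

Let $G\leq\pi\times\{\pm1\}$ be the image of $\pi_1(S)$ under $f_0$ and the orientation character.

\begin{mainthm}\label{thm:B}
Suppose that $f_0$ satisfies \eqref{star} and is $s$-characteristic. Then $f_0$ and $f_1$ are concordant if and only if $e(f_0)=e(f_1)$ and there is a homotopy $F$ from $f_0$ to $f_1$ for which the following invariants vanish in turn:
\begin{enumerate}[label=(\roman*)]
\item the class $\mu(F)$;
\item a class $\kappa(F)$ in a quotient of $\coker\big(H_1(H;\Z/2)\to H_1(\pi;\Z/2)\big)$;
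\item a class $\rho(F)\in H_1(S;\Z/2)$;
\item a class $\theta(F)$ in a subquotient of a twisted $\Spin$-bordism group of 3-manifolds over $BG$.
\end{enumerate}
Each of these depends only on the homotopy class of $F$ rel.\ boundary.
\end{mainthm}

The class $\kappa$ is an analogue of Stong's invariant, defined for every genus. The class $\rho$ compares the Rokhlin quadratic forms of the two surfaces. In case (a), both $\mu$ and $\kappa$ lie in the zero group, and we obtain the following. No dual sphere is needed.

\begin{maincor}\label{cor:C}
Suppose that $f_0$ is surjective on fundamental groups.
\begin{enumerate}[label=(\roman*)]
\item If $f_0$ is not $s$-characteristic, then $f_0$ and $f_1$ are concordant if and only if they are homotopic and $e(f_0)=e(f_1)$.
\item If $f_0$ is $s$-characteristic, then the embeddings which are homotopic to $f_0$ and have the same normal Euler number form finitely many concordance classes. Their number is at most
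\[
|H_1(S;\Z/2)|\cdot|H_1(G;\Z/2)|\cdot|H_2(G;\Z/2)|.
\]
\end{enumerate}
\end{maincor}

If $H$ has odd order, the last two obstructions can be removed by reparametrising $\Sigma_1$.

\begin{maincor}\label{cor:D}
Suppose that $f_0$ satisfies \eqref{star} and that $H$ is finite of odd order. Then the submanifolds $\Sigma_0$ and $\Sigma_1$ are concordant if and only if they have the same normal Euler number and, for some parametrisations, there is a homotopy $F$ with $\mu(F)=0$ and, in the $s$-characteristic case, $\kappa(F)=0$.

In particular, if $H=\pi$ has odd order, they are concordant if and only if they have homotopic parametrisations and the same normal Euler number.
\end{maincor}

When $\pi=1$, maps $S\to X$ with given boundary are classified up to homotopy by their homology class, with $\Z$-coefficients if $S$ is orientable and $\Z/2$-coefficients otherwise. So for compact smooth $X$, Hellsten's theorem is the case $\pi=1$ of Corollary~\ref{cor:D}.

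Finally, we show that neither hypothesis of Theorem~\ref{thm:A} can be dropped.

\begin{mainthm}\label{thm:E}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $K_0,K_1\subset S^3$ be knots. The tori $S^1\times K_0$ and $S^1\times K_1$ are concordant in $S^1\times S^3$ if and only if $\Arf(K_0)=\Arf(K_1)$.
\item There are two null-homotopic tori in $(S^1\times S^3)\#\C\mathbb{P}^2$ which are not $s$-characteristic and not concordant, although the group \eqref{eq:Q} is zero.
\end{enumerate}
\end{mainthm}

\subsection{From homotopies to cobordisms}
The proofs have two steps. The first replaces $F$ by an embedded 3-manifold $Y\subset X\times I$ whose fundamental group still has image $G$. Double curves of a single lift of $F$ can simply be resolved. The other double curves bound a surface $D$ when $\mu(F)=0$, and we remove them by inserting a bundle of Hopf links over $D$. This requires a framing condition on $D$, which is measured by $\kappa$.

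Bordism invariants of double point sets are due to Dax \cite{Dax} and Hatcher--Quinn \cite{HQ}. The existence of a secondary obstruction in $H_1(\pi;\Z/2)$ was discovered by Stong \cite{Sto}, who worked by simplifying the singular link in the domain.

\subsection{From cobordisms to concordances}
The second step turns $Y$ into $S\times I$ by ambient Dehn surgery. This is the method of \cite{Ker,Sun,Hel}, and in high dimensions of Cappell--Shaneson \cite{CS}. To make it work when $\pi\neq1$, we choose the surgeries from a bordism over $BG$, as in Kreck's modified surgery \cite{Kre}. In the $s$-characteristic case we control the framings with a twisted form of the characteristic structures of Kirby--Taylor \cite[\S6]{KT}.

\subsection{What is not proved}
We do not classify surfaces which fail \eqref{star}. Without \eqref{star} there are further obstructions of the type of Milnor's invariants \cite{MS}. Moreover, the case of spheres in $S^1\times D^3$ is tied to the open question of whether all 2-links in $S^4$ are slice \cite{KM2}. We also do not determine which values of our invariants are realised, or prove that $\kappa$ equals Stong's invariant for spheres. We compute the indeterminacy of $\theta$ only when $S$ is orientable and $H=\pi$.

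\subsection*{Conventions}
We work in the smooth category and smooth corners without comment. By Daher--Powell \cite{DP}, smooth surfaces which are locally flatly concordant are smoothly concordant, so the results apply equally to locally flat concordance. Unlike \cite{Hel}, we assume that $X$ is compact. This is needed in Lemma~\ref{lem:tubes}.

\subsection*{Organisation}
Section~\ref{sec:labels} introduces labelled immersions. In Section~\ref{sec:double} we define $\mu$ and $\kappa$ and carry out the first step. In Section~\ref{sec:surgery} we define $\rho$ and $\theta$ and carry out the second. Theorems~\ref{thm:A} and \ref{thm:B} and their corollaries are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:E} in Section~\ref{sec:examples}.

\section{Labelled immersions}\label{sec:labels}

In this section we describe the 3-manifolds which will replace a homotopy, and simplify their complements. Write $W=X\times I$ and $M=S\times I$. A tilde denotes the preimage in the universal cover $\wt W$. Let $u\in H^2(W;\Z/2)=H^2(X;\Z/2)$ be dual to $\Sigma_0$, and define
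\[
\chi\colon\pi_2(W)\to\Z/2,\qquad \chi(A)=\langle w_2(W)+u,A\rangle.
\]
Thus $\Sigma_0$ is $s$-characteristic if and only if $\chi=0$.

\subsection{Labels}
Let $N$ be a manifold with a map to $W$. Let $\wh N\to N$ be the principal $(\pi\times\{\pm1\})$-bundle whose fibre over $p$ consists of a lift of the image of $p$ to $\wt W$, together with an orientation of $T_pN$. Mapping $S$ by $f_0$, put
\[
\Lambda^\pm=\pi_0(\wh S)\cong(\pi\times\{\pm1\})/G.
\]
Write $x\mapsto\bar x$ for the action of $-1$. The quotient of $\Lambda^\pm$ by this involution is $\Lambda=\pi/H$, the set of components of $\wt\Sigma_0$.

A \textit{labelling} of $N$ is a locally constant equivariant map $\wh N\to\Lambda^\pm$. Equivalently, it is a reduction of the structure group of $\wh N$ to $G$. The tautological labelling of $S\times\{0\}$ extends uniquely over any homotopy $F$. Since $W$ is oriented, we may use coorientations of immersed sheets in place of orientations.

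\begin{definition}
An \textit{$F$-immersion} is a labelled generic proper immersion of a compact 3-manifold $Y$ in $W$ such that $\del Y=\del M$, the map and the labelling agree with those of $F$ on the boundary, and $Y$ is bordant to $F$ rel.\ boundary as a labelled manifold with a map to $W$. An \textit{$F$-cobordism} is an embedded $F$-immersion.
\end{definition}

We also write $Y$ for the image. Note that $Y$ is dual to $u$, as one sees by restricting to $X\times\{0\}$.

\begin{lemma}\label{lem:immersion}
A homotopy $F$ is homotopic rel.\ boundary to an immersion if and only if $e(f_0)=e(f_1)$.
\end{lemma}
\begin{proof}
We may assume that $F$ is a product near $\del M$. By Hirsch's theorem \cite{Hir}, the question is whether the monomorphism $TM\to F^*TW$ given near $\del M$ extends over $M$. The space of monomorphisms at a point is homotopy equivalent to $\SO(5)/\SO(2)$. This is simply-connected, and its second homotopy group is the subgroup $2\Z\leq\pi_1(\SO(2))$. So the only obstruction lies in $H^3(M,\del M;\Z^{w_1})\cong\Z$. By naturality, twice this obstruction is the obstruction to extending the normal plane bundle of $\del M$ over $M$ with orientation character $w_1(M)$. That is the normal Euler number of $\del M$ in $\del W$, namely $\pm(e(f_1)-e(f_0))$.
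\end{proof}

For the rest of Sections~\ref{sec:labels}--\ref{sec:surgery} we assume \eqref{star} and $e(f_0)=e(f_1)$. In particular, $F$-immersions exist.

\subsection{Meridians}
For an $F$-immersion $Y$, let $K_Y$ be the kernel of the surjection $\pi_1(W\setminus Y)\to\pi$. The next lemma generalises \cite[Proposition 4.3]{Sun}.

\begin{lemma}\label{lem:tubes}
After finitely many ambient 0-surgeries which respect the labelling, $Y$ is connected and $K_Y$ is cyclic, generated by any meridian. In case (b), $K_Y$ is then trivial.
\end{lemma}
\begin{proof}
A tube along a given arc can match the orientations at its two ends in either way. As $\Lambda^\pm$ is transitive, we can therefore join any two components of $Y$ by a tube over which the labelling extends. So assume that $Y$ is connected. Write $\Gamma=\pi_1(W\setminus Y)$ and $K=K_Y$.

The group $K/[K,K]=H_1(\wt W\setminus\wt Y)$ is generated by meridians, and those of any one component of $\wt Y$ agree up to sign. In case (a), $\wt Y$ is connected, so this group is cyclic and generated by any meridian. In case (b), every component of $\wt Y$ meets $\wt\Sigma_0$, so the group is trivial. Hence $\Gamma/[K,K]$ is an extension of $\pi$ by a cyclic group, and is finitely presented. Since $\Gamma$ is finitely generated, $[K,K]$ is the normal closure of a finite set.

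Fix a meridian $m$. Its conjugates generate $K$, so $[K,K]$ is the normal closure of the elements $[m,g]$ with $g\in K$. Finitely many of them, say for $g_1,\dots,g_r$, therefore suffice. For each $j$, attach a tube which has both feet in a small ball of $Y$ next to $m$ and runs along $g_j$. Choose it so that an orientation of the ball extends over it. The labelling extends, because $g_j$ is trivial in $\pi$. By van Kampen's theorem, this tube adds exactly the relation $[m,g_j]=1$. So the tubes replace $\Gamma$ by $\Gamma/[K,K]$.
\end{proof}

The tubes do not change the double curves of $Y$. By general position, they can be chosen to miss any given surface in $W$.

\begin{lemma}\label{lem:sphere}
Suppose that $\chi\neq0$, let $Y$ be as in the conclusion of Lemma~\ref{lem:tubes}, and let $m$ be a meridian. Then for some $n\in\Z$ there is a null-homotopy of $m^n$ in $W\setminus Y$ whose union with $n$ normal discs is a sphere $A$ with $\chi(A)=1$.
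\end{lemma}
\begin{proof}
Choose $A_0\in\pi_2(W)=H_2(\wt W)$ with $\chi(A_0)=1$.

In case (a), the group $H_2(\wt W,\wt W\setminus\wt Y)$ is generated by one normal disc. So $A_0$ is represented by $n$ normal discs together with a 2-chain in $\wt W\setminus\wt Y$. Since $K_Y$ is cyclic, $m^n$ is null-homotopic in this complement. Moreover $H_2(K_Y;\Z)=0$, so by Hopf's theorem every class in $H_2(\wt W\setminus\wt Y)$ is spherical. Hence the chain is homologous rel.\ boundary to a disc.

In case (b), suppose first that some sphere $A$ meeting $Y$ transversely in a single point has $\chi(A)=1$. Move that point along $Y$ to the centre of $m$, and take $n=1$. Otherwise, make $A_0$ transverse to $Y$, and replace a small disc around each intersection point by a null-homotopy of its boundary in $W\setminus Y$. Each replacement adds a sphere which meets $Y$ once, so does not change $\chi$. We obtain a sphere in $W\setminus Y$ with $\chi=1$, and take $n=0$.
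\end{proof}

We use this as follows. Suppose that a surface has interior in $W\setminus Y$, and that along its boundary it leaves a sheet of $Y$ in the direction of a normal field. Give the field $n$ extra turns about the sheet, and take the boundary sum with the null-homotopy above. The new surface has the same boundary, and its interior again misses $Y$. Up to homotopy rel.\ boundary, it is the connected sum of the old surface with $A$. We call this \textit{twisting by $A$}.

\section{Removing double curves}\label{sec:double}

In this section we determine when an $F$-cobordism exists. The double points of an $F$-immersion $Y$ form a closed 1-manifold, and there are no triple points. After lifting a double point to $\wt W$, each of the two sheets has a label in $\Lambda$. We call the double curve \textit{diagonal} if these labels are equal, and \textit{off-diagonal} otherwise.

\begin{lemma}\label{lem:diagonal}
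An $F$-immersion can be modified near its diagonal double curves to give an $F$-immersion with no diagonal double curves.
\end{lemma}
\begin{proof}
The normal space to a double curve is a sum $P_1\oplus P_2$ of two planes, one in each sheet, which the monodromy may exchange. For an isometry $\varphi\colon P_1\to P_2$, the graph of $a\mapsto\varepsilon\varphi(a)/|a|^2$ is an annulus which can replace the two discs. It is unchanged if we exchange the planes and invert $\varphi$.

The isometries form two circles. These are distinguished by the orientation $(e_1,e_2,\varphi e_1,\varphi e_2)$ of the normal space, where $e_1,e_2$ is any basis of $P_1$. Since $W$ is orientable, the monodromy preserves each circle. The two circles give the two ways of matching the orientations of the sheets across the annulus. So along a diagonal curve, at least one of them matches the labels in $\Lambda^\pm$. The resulting circle bundle over the curve has a section, and we use it to resolve the curve. This is a fibrewise 0-surgery, and its trace is a labelled bordism.
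\end{proof}

\subsection{The invariant $\mu$}
Let $\fS$ be the group of order 8 which acts on $\C^2$ by conjugating either coordinate and by exchanging the coordinates. It fixes the vector $(1,1)$, so it acts on the real orthogonal complement $\R^3$ of this vector. Let $\det\colon\fS\to\{\pm1\}$ be the determinant of either action. The group $\pi\times\fS$ acts on
\[
\cP=\big\{(x,y)\in\Lambda^\pm\times\Lambda^\pm \mid y\neq x,\ y\neq\bar x\big\},
\]
where conjugating a coordinate applies the involution to that entry. The orbits correspond to the $\pi$-orbits of unordered pairs of distinct elements of $\Lambda$.

\begin{definition}
A \textit{double labelling} of a manifold $D$ with a map to $W$ consists of:
\begin{itemize}
\item a principal $\fS$-bundle over $D$, whose associated flat $\R^3$-bundle we call $E$;
\item a locally constant equivariant map to $\cP$ from the fibre product of this bundle with the pullback of $\wt W$;
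\item an orientation of $TD\oplus E$.
\end{itemize}
\end{definition}

A doubly labelled manifold is the same as a manifold with a map to $(\wt W\times E\fS\times\cP)/(\pi\times\fS)$ and an orientation twisted by $\det$. Twisted oriented bordism agrees with homology in degrees at most 3, and $\wt W$ is simply-connected. So the bordism group of closed doubly labelled 1-manifolds is
\[
\cQ=H_1\big(\pi\times\fS;\Z[\cP]\otimes\det\big).
\]
If $S$ is orientable, then $\fS$ acts freely on $\cP$, and Shapiro's lemma identifies $\cQ$ with \eqref{eq:Q}.

Let $C$ be the union of the off-diagonal double curves of $Y$. Its normal bundle is locally $N_1\oplus N_2$, where $N_j$ is the normal plane of the $j$-th sheet. The ways of ordering and coorienting the two sheets form a principal $\fS$-bundle. Each such choice determines a pair of labels and an orientation of $C$. So $C$ is doubly labelled, and we set $\mu(Y)=[C]\in\cQ$.

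\subsection{The invariant $\kappa$}
Suppose that $\mu(Y)=0$, and let $D$ be a doubly labelled null-bordism of $C$. We allow closed components. Choose unit sections $s_j$ of $N_j$ along $C$, exchanged whenever the sheets are, and put $s=s_1+s_2$. Together with the coorientations, the $s_j$ identify $N_1\oplus N_2$ with $\C^2$ up to the action of $\fS$. Hence $N_1\oplus N_2\cong\R s\oplus E$. Sending the inward normal of $D$ to $s$, we obtain an isomorphism $TD\oplus E\cong TW$ over $C$. We choose sign conventions so that it preserves orientations.

For a component $D_i$ of $D$, let $o(D_i)\in\pi_1(\SO(5))=\Z/2$ be the obstruction to extending this isomorphism over $D_i$. It is the relative second Stiefel--Whitney number of $TW-TD-E$. Let $D_i^s$ be $D_i$ with its boundary pushed off $Y$ along $s$, and put
\[
k(D_i)=o(D_i)+D_i^s\cdot Y\in\Z/2.
\]
Adding a full turn to $s_1$ or $s_2$ changes both terms by 1, so $k$ does not depend on $s$. Both terms are invariant under bordism rel.\ boundary, and additive under gluing. Taking a connected sum with a sphere $A$ changes $k$ by $\chi(A)$.

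Now assume that $\chi=0$. Let
\[
\cA=H_0\big(\pi;\ker(\Z/2[\Lambda]\to\Z/2)\big)\cong\coker\big(H_1(H;\Z/2)\to H_1(\pi;\Z/2)\big),
\]
where the map $\Z/2[\Lambda]\to\Z/2$ is the augmentation. If $D_i$ has labels $x_i,y_i\in\Lambda$, then $x_i+y_i\in\cA$ is well defined. Put
\[
\kappa(D)=\sum_i k(D_i)\,(x_i+y_i)\in\cA.
\]
For closed $D$ we have $D_i\cdot Y=\langle u,D_i\rangle$. So the values of $\kappa$ on closed doubly labelled surfaces form a subgroup $\cR\leq\cA$ which does not depend on $Y$. Two null-bordisms of $C$ glue to a closed surface, so $\kappa(Y)=[\kappa(D)]\in\cA/\cR$ is well defined. If it vanishes, we can add closed components to $D$ to arrange that $\kappa(D)=0$.

\begin{lemma}\label{lem:invariance}
The classes $\mu(Y)$ and $\kappa(Y)$ are the same for all $F$-immersions $Y$.
\end{lemma}
\begin{proof}
Let $V$ be a labelled bordism between $F$-immersions $Y_0$ and $Y_1$, and map it generically and properly to $W\times I$. Let $J$ be the set of unordered pairs of points of $V$ which have the same image and different labels in $\Lambda$. Such pairs stay away from the diagonal of $V\times V$. The singular set of the map has codimension 3 in $V$. So by a dimension count, $V$ is immersed at both points of each pair, and at any third point with the same image.

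Thus $J$ is a compact doubly labelled surface with boundary $C_0\sqcup C_1$, where $C_i$ is the off-diagonal double set of $Y_i$. It is immersed with normal bundle $N_1\oplus N_2$, and crosses a third sheet transversely at finitely many triple points. In particular, $\mu(Y_0)=\mu(Y_1)$.

If $D_0$ is a null-bordism of $C_0$, then the projection $D_1$ of $D_0\cup J$ to $W$ is a null-bordism of $C_1$. Extend $s_1$ and $s_2$ generically from $C_0\sqcup C_1$ over $J$. Away from their zeros they identify $N_1\oplus N_2$ with $\R\oplus E$, and each zero contributes 1 to $o$. By homological invariance of intersection numbers,
\[
D_1^s\cdot Y_1=D_0^s\cdot Y_0+J^s\cdot V
\]
on each component of $D_1$, where $J^s$ is the push-off of $J$ along $s$. The surface $J^s$ meets $V$ once for each zero, and once for each passage of $J$ through a triple point. So the zeros contribute nothing to $k$. A triple point with labels $x,y,z$, not necessarily distinct, contributes $(x+y)+(y+z)+(z+x)=0$ to $\kappa$. Hence $\kappa(D_0)=\kappa(D_1)$.
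\end{proof}

We therefore write $\mu(F)$ and $\kappa(F)$.

\begin{remark}
If $H=1$ and $S$ is orientable, then $\cR=0$, so $\kappa(F)\in H_1(\pi;\Z/2)$. Indeed, a closed connected doubly labelled surface is then an oriented surface in a cover of $W$ whose fundamental group has order at most 2. The second homology of such a cover is spherical, and $k=\chi=0$ on spheres.
\end{remark}

We will need two local models. In $S^5\subset\C^3$, let $S_j=\{z_j=0\}$. The double curve $S_1\cap S_2$ bounds the disc
\[
D_{12}=\{z_1=z_2\in\R_{\geq0}\}\cap S^5,
\]
whose interior misses $S_1\cup S_2$ and meets $S_3$ transversely in one point. The constant vectors $(i,0,0)$, $(0,i,0)$ and $(1,-1,0)$ frame its normal bundle, so $o(D_{12})=0$. Define $D_{13}$ and $D_{23}$ in the same way. Remove a point from $S^5$, place the configuration in a small ball of $W$, and give the spheres distinct labels.
\begin{itemize}
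\item The \textit{two-sphere model} $S_1\cup S_2$ has one double curve, which bounds a disc with $k=0$.
\item The \textit{three-sphere model} $S_1\cup S_2\cup S_3$ has three double curves, each of which bounds a disc with $k=1$.
\end{itemize}
Adding either model to an $F$-immersion gives an $F$-immersion.

\subsection{Existence of $F$-cobordisms}

\begin{proposition}\label{prop:embed}
An $F$-cobordism exists if and only if $\mu(F)=0$ and, when $\chi=0$, also $\kappa(F)=0$.
\end{proposition}
\begin{proof}
The conditions are necessary by Lemma~\ref{lem:invariance}. For the converse, let $Y$ be an $F$-immersion. By Lemma~\ref{lem:diagonal}, we may assume that it has no diagonal double curves. In case (a), $\Lambda$ is a single point and we are done. So assume (b), and let $D$ be a null-bordism of $C$.

We first arrange that every component of $D$ has non-empty boundary and, if $\chi=0$, has $k=0$. If $\chi\neq0$, we just discard the closed components. If $\chi=0$, choose $D$ with $\kappa(D)=0$. Since the simplex with vertex set $\Lambda$ is acyclic, $\cA$ is the $\Z/2$-vector space on the $\pi$-orbits of unordered pairs, modulo the relations
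\[
\{x,y\}+\{y,z\}+\{z,x\}=0
\]
for distinct $x,y,z$. So after adding three-sphere models, the sum of $k$ over the components belonging to any one orbit is zero. After adding two-sphere models, each orbit which occurs has a component with non-empty boundary. Two components belonging to the same orbit can be joined by a tube over which the double labelling extends, and $k$ is additive. Joining all the components in each orbit gives what we want.

Next we make $D$ disjoint from $Y$ in its interior, with $o=0$. By Lemma~\ref{lem:tubes}, we may assume that $K_Y=1$. Make $D^s$ transverse to $Y$, and replace a small disc around each intersection point by a null-homotopy of its boundary in $W\setminus Y$. The double labelling is carried along, since we only alter the map on discs. Now $k=o$ on every component. If $\chi=0$, then $k$ has not changed, so $o=0$. If $\chi\neq0$, we twist each component with $o=1$ by a sphere from Lemma~\ref{lem:sphere}, which changes $k$ by 1.

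By general position, we may now take $D$ to be embedded, to leave $C$ in the direction of $s$, and to have interior disjoint from $Y$. Since $\pi_1(\SO(3))\cong\pi_1(\SO(5))$ and $o=0$, the isomorphism $E\cong N_WD$ given over $C$ extends over $D$.

A tubular neighbourhood of $C$ is the bundle associated to the action of $\fS$ on $D^4\subset\C^2$. In each fibre the sheets of $Y$ are the coordinate axes, and $D$ is the ray through $(1,1)$. The axes meet $S^3$ in an $\fS$-invariant Hopf link $\mathfrak h$, which lies outside a small cap centred on this ray. Stereographic projection identifies the complement of the cap equivariantly with a ball in $\R^3$.

Let $N$ be the union of this neighbourhood of $C$ with a thin tubular neighbourhood of $D$. Then $N$ is a copy of the normal disc bundle of $D$. The intersection $Y\cap\del N$ is the bundle of Hopf links over $\del D$ associated to $\mathfrak h\subset\R^3$ by the isomorphism $E\cong N_WD$. As that isomorphism extends over $D$, so does the bundle of Hopf links. Replace $Y\cap N$ by this bundle over $D$. The result is embedded.

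Coorient the $j$-th component of $\mathfrak h$ by the coordinate $z_j$, and give it the $j$-th label of $D$. This extends the labelling of $Y\setminus N$. Finally, consider the abstract bundle over $D$ whose fibre is the disjoint union of the two discs bounded by $\mathfrak h$. Attach it to $Y\times I$ along its part over $\del D$. The map to $W$ and the labelling extend over it, which gives a labelled bordism from $Y$ to the new manifold. So we have constructed an $F$-cobordism.
\end{proof}

\section{Ambient surgery}\label{sec:surgery}

In this section we decide when an $F$-cobordism can be surgered into a concordance. We first set up the structures which are needed when $\chi=0$.

\subsection{Characteristic structures}
Suppose that $\chi=0$. By Hopf's exact sequence, $w_2(W)+u$ is the pullback of a unique class $v\in H^2(\pi;\Z/2)$. Let $\pi'$ be the corresponding central extension of $\pi$ by $\{\pm1\}$.

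Let $\xi$ be an oriented stable vector bundle over a space equipped with a principal $\pi$-bundle. A \textit{twisted $\Spin$-structure} on $\xi$ is a lift of the structure group from $\SO\times\pi$ to $(\Spin\times\pi')/\{\pm1\}$. One exists if and only if $w_2(\xi)+v=0$, and the isomorphism classes then form a torsor over $H^1(-;\Z/2)$.

Let $Z=X\times I^r$ with $r\leq2$, and let $N\subset Z$ be a properly embedded compact submanifold of codimension 2 which is dual to $u$. A \textit{characteristic structure} on $(Z,N)$ is a twisted $\Spin$-structure on $Z\setminus N$ which does not extend over any normal disc of $N$. For $v=0$ this is the notion studied in \cite[\S6]{KT}.

\begin{lemma}\label{lem:char}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Characteristic structures on $(Z,N)$ exist, and form a torsor over $H^1(Z;\Z/2)$.
\item Suppose that $N'$ has the same boundary as $N$, and the same class in $H_*(Z,\del N;\Z/2)$. Then the restriction to $\del Z$ of a characteristic structure on $(Z,N)$ extends to one on $(Z,N')$.
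\item A characteristic structure induces a twisted $\Spin$-structure on $TN\oplus\det TN$, compatibly with passing to the boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
We use $\Z/2$-coefficients. The class $w_2(Z)+v=u$ vanishes on $Z\setminus N$, so $Z\setminus N$ has a twisted $\Spin$-structure. The obstruction to extending it over $Z$ is a class in $H^2(Z,Z\setminus N)$ which maps to $u$. The structure is characteristic exactly when this obstruction is the Thom class, which also maps to $u$. Changing the structure by $a\in H^1(Z\setminus N)$ changes the obstruction by the coboundary of $a$. So (i) follows from the exact sequence of the pair and the vanishing of $H^1(Z,Z\setminus N)$.

For (ii), the obstruction to extending the structure on $\del Z\setminus\del N$ over $Z$ lies in $H^2(Z,\del Z\setminus\del N)$, and is dual to $[N]=[N']$. So it is the image of the Thom class of $N'$. Now repeat the argument for (i) with $N'$ in place of $N$, working relative to $\del Z\setminus\del N$.

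For (iii), let $p$ be the projection of the normal circle bundle of $N$. The pullback of the normal bundle under $p$ has a tautological section, and its determinant is $p^*\det TN$ because $Z$ is oriented. So over the circle bundle,
\[
TZ\cong p^*(TN\oplus\det TN)\oplus\R.
\]
Along each fibre, this isomorphism differs from a constant one by a generator of $\pi_1(\SO(2))$. The induced structure on $p^*(TN\oplus\det TN)$ is therefore trivial along the fibres, and descends to $N$.
\end{proof}

Fix a characteristic structure on $(X,\Sigma_0)$. By (i), it extends uniquely over $(W,Y)$ for each $F$-cobordism $Y$. It extends further over the trace in $W\times I$ of any ambient surgery on $Y$.

Let $w\colon G\to\{\pm1\}$ be the projection. A \textit{$B$-structure} on a manifold $N$ is a principal $G$-bundle together with an identification of the double cover given by $w$ with the orientation cover. When $\chi=0$, we also include a twisted $\Spin$-structure on $TN\oplus\det TN$. In either case, every $F$-cobordism has a $B$-structure, and so does the trace of every labelled ambient surgery on it.

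\subsection{The invariants $\rho$ and $\theta$}
Continue to assume that $\chi=0$, and let $\Omega_3(B)$ be the bordism group of closed 3-manifolds with $B$-structures. There is a spectral sequence converging to $\Omega_*(B)$ with $E^2_{p,q}=H_p(G;\Omega_q^{\Spin})$, where $G$ acts through $w$; see \cite{Tei}. Since $\Omega_q^{\Spin}$ is $\Z,\Z/2,\Z/2,0$ for $q=0,1,2,3$, the group
\[
\cT=\ker\big(\Omega_3(B)\to H_3(G;\Z^w)\big)
\]
is an extension of a subquotient of $H_2(G;\Z/2)$ by a quotient of $H_1(G;\Z/2)$.

Let $Y$ be an $F$-cobordism, and give $M$ the $G$-bundle coming from $F$. Define
\[
\rho(F)\in H^2(M,\del M;\Z/2)\cong H_1(S;\Z/2)
\]
to be the obstruction to extending the twisted $\Spin$-structure on $\del Y=\del M$ over $M$. By Lemma~\ref{lem:char}(ii), it does not depend on $Y$.

Suppose that $\rho(F)=0$. The extensions form a torsor over $H^1(M,\del M;\Z/2)$, so there are at most two. Let $\Theta(Y)\subseteq\Omega_3(B)$ be the set of resulting classes $[Y\cup-M]$. It lies in $\cT$, because $Y$ and $M$ are bordant as labelled manifolds. If two cobordisms with matching characteristic structures are stacked, then $\rho$ adds. Moreover, the sum of a class from each set $\Theta$ is a class for the stacked cobordism. The bordism which shows this is obtained by attaching $S\times I\times I$ to the two closed 3-manifolds along their copies of the middle surface.

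Let $\cI\subseteq\cT$ be the union of the sets $\Theta(Y)$, taken over all $F_0$-cobordisms $Y$, where $F_0$ is the constant homotopy of $f_0$. It contains 0 and is closed under addition. As $\cT$ has finite exponent, $\cI$ is a subgroup.

\begin{lemma}\label{lem:theta}
If $\rho(F)=0$, then the union of the sets $\Theta(Y)$ over all $F$-cobordisms $Y$ is a single coset $\theta(F)\in\cT/\cI$.
\end{lemma}
\begin{proof}
Let $Y$ and $Y'$ be $F$-cobordisms, with $a\in\Theta(Y)$ and $a'\in\Theta(Y')$. Let $\overline Y$ be $Y$ turned upside down, and choose $b\in\Theta(\overline Y)$. Stacking either $Y$ or $Y'$ with $\overline Y$ gives an $F_0$-cobordism. So $a+b$ and $a'+b$ both lie in $\cI$, and hence so does $a-a'$. Conversely, stacking an $F_0$-cobordism with $Y$ changes $a$ by any chosen element of $\cI$.
\end{proof}

\begin{remark}
Suppose that $S$ is orientable and $H=\pi$, so that a labelling is just an orientation. Homologous oriented submanifolds of codimension 2 with the same boundary are cobordant rel.\ boundary by an embedded oriented cobordism; see \cite{Tho} and \cite[Theorem 1.2]{Hel}. By Lemma~\ref{lem:char}, such a cobordism is a $B$-bordism. So $\cI=\Theta(\Sigma_0\times I)$. This is zero if $\del S\neq\varnothing$. If $S$ is closed, it is generated by $[S\times S^1]$, where the circle has its non-bounding $\Spin$-structure.
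\end{remark}

\subsection{Surgering a cobordism into a concordance}

\begin{proposition}\label{prop:surgery}
Let $Y$ be an $F$-cobordism. Give $M$ any $B$-structure whose holonomy $\pi_1(M)\to G$ is surjective. Let $\psi\colon\del M\to\del Y$ be a diffeomorphism of $B$-manifolds such that $Y\cup_\psi-M$ is null-bordant as a $B$-manifold. Then $\psi$ extends to a proper embedding $M\to W$.
\end{proposition}

Here $\chi$ may be zero or non-zero, and the meaning of $B$ depends on which.

\begin{proof}
Ambient 0-surgeries are $B$-bordisms, so we may assume that $Y$ is as in the conclusion of Lemma~\ref{lem:tubes}. Since $Y$ contains $\Sigma_0$, the holonomy $\pi_1(Y)\to G$ is surjective. Let $V$ be a connected $B$-bordism rel.\ boundary from $Y$ to $M$. Choose a handle decomposition of $V$ rel.\ $Y$ with no 0-handles or 4-handles.

We first eliminate the 1-handles. For each of them, join its feet by an arc in $Y$ such that the resulting loop has trivial holonomy. Slide the feet together along these arcs. The union of $Y\times I$ with the 1-handles is then a boundary connected sum of $Y\times I$ with copies of $S^1\times D^3$, whose cores have trivial holonomy. Perform surgery on each core, choosing a framing for which the $B$-structure extends. This replaces each $S^1\times D^3$ by $D^2\times S^2$, and so replaces each 1-handle by a 2-handle.

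The holonomy of $M$ is also surjective, so the same argument from the other end eliminates the 3-handles. Thus $M$ is obtained from $Y$, rel.\ boundary, by surgery on a framed link, and the $B$-structure extends over the trace. We show that all these surgeries can be performed ambiently.

Let $\gamma$ be a component of the link, with framing $\varphi$. It has trivial holonomy, so it is null-homotopic in $W$ and the normal bundle of $Y$ is trivial over it. A push-off of $\gamma$ lies in $K_Y$, which is generated by a meridian. So some push-off is null-homotopic in $W\setminus Y$. By general position, $\gamma$ bounds an embedded disc $\Delta$ which leaves $Y$ in a normal direction and whose interior misses $Y$.

The surgery can be performed along $\Delta$ if $\varphi$ extends to a 2-frame in the rank 3 bundle $N_W\Delta$. The obstruction lies in $\pi_1(\SO(3))=\Z/2$, and changes when a twist is added to $\varphi$. So the framings which extend form exactly one of the two parity classes; compare \cite{Sun,KM1}.

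Suppose that $\chi\neq0$. The obstruction is the same as the obstruction to extending an isomorphism $T\Delta\oplus\R^3\cong TW$ from $\gamma$ over $\Delta$. Twist $\Delta$ by a sphere $A$ from Lemma~\ref{lem:sphere}. The $n$ extra turns change the obstruction by $n$, and the connected sum with $A$ changes it by $\langle w_2(W),A\rangle$. The total change is $\chi(A)=1$. So we can choose $\Delta$ such that $\varphi$ extends.

Suppose that $\chi=0$. The $B$-structure on $Y\times I$ extends over a 2-handle attached along $\gamma$ for exactly one parity class of framings, and this class contains $\varphi$. On the other hand, a framing which extends over $\Delta$ gives an ambient surgery, whose trace has a $B$-structure by Lemma~\ref{lem:char}. So the two parity classes coincide, and $\varphi$ extends over $\Delta$.

Since $W$ has dimension 5, the discs for the different components of the link can be made disjoint. Performing all the surgeries ambiently gives the required embedding of $M$.
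\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:B}]
Suppose that $F$ is a concordance. Then $e(f_0)=e(f_1)$ by Lemma~\ref{lem:immersion}. The image $Y$ of $F$ is an $F$-cobordism, so $\mu(F)$ and, when defined, $\kappa(F)$ vanish. If $\chi=0$, we can give $M$ the $B$-structure of $Y$. So $\rho(F)=0$, and $\theta(F)$ is represented by the double of $Y$, which bounds.

Conversely, suppose that the stated conditions hold. Proposition~\ref{prop:embed} gives an $F$-cobordism $Y$. If $\chi\neq0$, then a labelled bordism from $Y$ to $F$ is a $B$-bordism. If $\chi=0$, then by Lemma~\ref{lem:theta} we can choose $Y$ such that $0\in\Theta(Y)$. In both cases, Proposition~\ref{prop:surgery} applies with $\psi$ the identity, and gives a concordance.

Finally, homotopies which are homotopic rel.\ boundary have the same $F$-immersions, and hence the same invariants.
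\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Since $\Lambda$ is a single point, $\cQ=\cA=0$. So (i) follows from Theorem~\ref{thm:A}.

For (ii), choose a homotopy from $f_0$ to each embedding under consideration, and sort the embeddings by the value of $\rho$. By additivity, any two in the same group are joined by a homotopy with $\rho=0$. In each group, choose a base embedding $f$, with the characteristic structure induced from $f_0$. For every other member, choose a cobordism from $f$ in the class of such a homotopy, and an element of its set $\Theta$.

Suppose that the same element $a\in\cT$ is chosen for cobordisms $Y'$ and $Y''$, ending at $f'$ and $f''$. Let $b\in\Theta(\overline{Y'})$. Stacking $\overline{Y'}$ with $Y'$ shows that $b+a$ lies in the subgroup $\cI$ belonging to $f'$. Stacking $\overline{Y'}$ with $Y''$ then gives a homotopy from $f'$ to $f''$ with $\theta=0$. So $f'$ and $f''$ are concordant by Theorem~\ref{thm:B}.

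Hence there are at most $|H_1(S;\Z/2)|\cdot|\cT|$ classes, and $|\cT|\leq|H_1(G;\Z/2)|\cdot|H_2(G;\Z/2)|$. This is finite, because $G$ is isomorphic to $\pi$ or to $\pi\times\Z/2$.
\end{proof}

For the next proof we recall some facts from \cite{KT}. The $\Pin^-$-structures on a closed surface correspond to the functions $q\colon H_1(-;\Z/2)\to\Z/4$ with $q(a+b)=q(a)+q(b)+2\,a\cdot b$. Changing the structure by the dual of a curve $\gamma$ replaces $q(a)$ by $q(a)+2\,a\cdot\gamma$. It changes the Brown invariant, a bordism invariant in $\Z/8$, by $\pm2q(\gamma)$. Finally, the groups $\Omega_*^{\Pin^-}$ are 2-groups, and $\Omega_3^{\Pin^-}=0$.

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The conditions are necessary by Theorems~\ref{thm:A} and \ref{thm:B}, and sufficient by Theorem~\ref{thm:A} when $\chi\neq0$. So suppose that $\chi=0$, and let $Y$ be an $F$-cobordism given by Proposition~\ref{prop:embed}.

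Let $h=|H|$. Since $h$ is odd, the extension $\pi'$ splits uniquely over $H$. If $S$ is orientable, then $G=H$, a $B$-structure is an $H$-bundle with a $\Spin$-structure, and $\Omega_3(B)$ injects into $H_3(H;\Z)$. If $S$ is non-orientable, then $G=H\times\{\pm1\}$, a $B$-structure is an $H$-bundle with a $\Pin^-$-structure, and $\Omega_3(B)=0$. We regard $\Spin$-structures as $\Pin^-$-structures on oriented manifolds.

Let $q$ be the structure which $Y$ induces on $\del M$. Give $M$ a structure whose restriction $q'$ to $\del M$ agrees with $q$ on the copy $S\times\{0\}\cup\del S\times I$ of $S$. Then $q$ and $q'$ differ by the dual of a class in $H_1(S\times\{1\};\Z/2)$. Since $S$ is connected, this class is represented by a simple closed curve $\gamma$.

Both $q$ and $q'$ bound, so their Brown invariants agree, and therefore $q(\gamma)=0$. In particular $\gamma\cdot\gamma=0$, so there is a Dehn twist $\tau$ about $\gamma$. It satisfies
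\[
q(\tau_*a)=q\big(a+(a\cdot\gamma)\gamma\big)=q(a)+2\,a\cdot\gamma=q'(a),
\]
and so does every odd power of $\tau$.

The holonomy of $\gamma$ has order dividing $h$. So $\tau^h$ lifts to an automorphism of the $H$-bundle which is supported near $\gamma$. If $S$ is orientable, regluing $Y\cup-M$ by the $j$-th power of this automorphism changes its class in $H_3(H;\Z)$, which was zero, by $j$ times the class of a mapping torus. This group is annihilated by $h$. So in both cases $\psi=\tau^{h^2}$ is a diffeomorphism of $B$-manifolds for which $Y\cup_\psi-M$ bounds. By Proposition~\ref{prop:surgery}, $f_0$ is concordant to $f_1\circ\tau^{h^2}$.

The last statement of the corollary follows because $\cQ=\cA=0$ when $H=\pi$.
\end{proof}

\section{Examples}\label{sec:examples}

In this final section we prove Theorem~\ref{thm:E}. We use the following classical fact \cite{Rob,FK}; see also \cite{KT}. Let $\Phi\subset S^3\times I$ be an oriented surface from a knot $K_0$ to a knot $K_1$, with the $\Spin$-structure induced by the unique characteristic structure. Then this structure bounds on each $K_i$, and the closed surface obtained by capping off $\Phi$ with discs has Arf invariant $\Arf(K_0)+\Arf(K_1)$.

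\begin{proof}[Proof of Theorem~\ref{thm:E}(i)]
The tori carry the fundamental group of $S^1\times S^3$, and they are $s$-characteristic with $v=0$. So $\Omega_3(B)=\Omega_3^{\Spin}(S^1)\cong\Z/2$, detected by the Arf invariant of the preimage of a regular value.

Let $F$ be the product of $S^1$ with a homotopy from $K_0$ to $K_1$, and let $\Phi$ be as above. Since $H_2(S^3)=0$, the product $Y=S^1\times\Phi$ is an $F$-cobordism. Give it a product characteristic structure. The structure on $\del Y$ extends over $M$ as a product. Then $Y\cup-M$ is the product of $S^1$ with the union of $\Phi$ and an annulus, so its class is $\Arf(K_0)+\Arf(K_1)$. If this is zero, the tori are concordant by Proposition~\ref{prop:surgery}.

Conversely, let $Y\cong T^2\times I$ be a concordance between the two submanifolds, with the $\Spin$-structure induced by a characteristic structure. Let $\Phi$ be the preimage of a regular value of the projection $Y\to S^1$. This is an oriented surface in $S^3\times I$ from $K_0$ to $K_1$. Characteristic structures restrict to this slice, so the structure which $\Phi$ inherits from $Y$ has Arf invariant $\Arf(K_0)+\Arf(K_1)$.

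On each end of $Y$, the projection is a fibration with connected fibres. Two such fibrations of $T^2$ in the same homotopy class are isotopic, and any element of $H^1(Y,\del Y;\Z)\cong\Z$ can be realised by rotating the base circle. So the projection is homotopic rel.\ boundary to a fibration whose fibre is an annulus. Hence $\Phi$ is $\Spin$-bordant rel.\ boundary to an annulus, and its Arf invariant is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}(ii)]
Let $X=(S^1\times S^3)\#\C\mathbb{P}^2$, and let $\Sigma_0$ be an unknotted torus in a ball. Let $U$ be an unknotted sphere in a ball, so that $\pi_1(X\setminus U)$ is free on a meridian $m$ and a generator $t$ of $\pi$. Let $\Sigma_1$ be the torus obtained from $U$ by attaching a tube along an arc which represents $tmt^{-1}$.

Both tori lift to null-homologous tori in $\wt X$. So they are null-homotopic, have normal Euler number zero, and have $H=1$. They are not $s$-characteristic, because $\C\mathbb{P}^1$ has odd square. The group \eqref{eq:Q} vanishes, since $\Z$ acts freely on unordered pairs of distinct integers.

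Suppose that $Y$ is a concordance between them. Every class in $H_2(\wt W)$ has intersection number zero with every component of $\wt Y$. So $H_1(\wt W\setminus\wt Y)$ is free on the meridians of these components, and the same holds at each end. A curve on one component therefore has a linking number with each other component, which depends only on its homology class in its own component.

For $\Sigma_0$, all these linking numbers vanish. For $\Sigma_1$, a curve which runs once along the tube links the next lift once. This is a contradiction, since each end of a component of $\wt Y$ carries all of its first homology.
\end{proof}

\end{document}
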